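\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exms}[thm]{Examples}

\def\Bb{\mathcal{B}}
\def\Cc{\mathcal{C}}
\def\Dd{\mathcal{D}}
\def\Ff{\mathcal{F}}
\def\Jj{\mathcal{J}}
\def\Oo{\mathcal{O}}
\def\Ww{\mathcal{W}}
\def\GG{\mathbb{G}}
\def\MM{\mathbb{M}}
\def\OO{\mathbb{O}}
\def\PP{\mathbb{P}}
\def\UU{\mathbb{U}}
\def\ZZ{\mathbb{Z}}
\def\NN{\mathbb{N}}
\def\BB{\mathbf{B}}
\def\KK{\mathbf{K}}
\def\LL{\mathbf{L}}
\def\op{\mathrm{op}}
\def\st{\mathrm{st}}
\def\Map{\mathrm{Map}}
\def\Csp{\mathrm{Csp}}
\def\Diff{\mathrm{Diff}}
\def\Emb{\mathrm{Emb}}
\def\eps{\varepsilon}
\DeclareMathOperator*{\colim}{colim}

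\begin{document}

\setcounter{tocdepth}{1}

\title{Modular operads and infinite loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}The stable homology of a genus-graded modular operad of connected spaces obeys a dichotomy. In each degree, either it is independent of the number $n$ of legs, or its dimension grows at least like $2^n$. If the first alternative always holds, it is the homology of an infinite loop space. A crude bound on Betti numbers can thus replace stability theorems of Harer type.

As an application, in every dimension $d\geq2$, the homology of diffeomorphism groups becomes independent of the number of boundary spheres after stabilisation by $S^1\times S^{d-1}$, and the resulting stable moduli spaces are infinite loop spaces.

The underlying machine extends Segal's to operads, properads and modular operads. We determine the group-like objects in these three cases. Group-like modular operads are the same as connected spectra under the spectrum of the one-dimensional cobordism category.\end{abstract}

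\maketitle

\tableofcontents

\section*{Introduction}

Why is the stable moduli space of Riemann surfaces an infinite loop space? Tillmann's answer \cite{Ti} has two ingredients. The first is algebraic: surfaces can be glued along boundary circles, so that their moduli spaces form a \emph{modular operad} in the sense of Getzler-Kapranov \cite{GK}. The second is Harer's theorem \cite{Ha}, by which the homology in infinite genus does not depend on the number of boundary circles. This second ingredient rests on the connectivity of complexes of arcs, and each new situation has required new geometry: see Hatcher-Vogtmann \cite{HV} for automorphisms of free groups, Hatcher-Wahl \cite{HW} for mapping class groups of $3$-manifolds, and Galatius and Randal-Williams \cite{GRW2} for manifolds of even dimension. In the general theory of Basterra-Bobkova-Ponto-Tillmann-Yeakel \cite{BBPTY} it is an axiom. These authors point out that the lack of such a theorem is what keeps odd-dimensional manifolds out of their examples.

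We show that the second ingredient follows from the first, up to an estimate which is elementary in practice and cannot be dropped. The simplest form of our main result (Corollary \ref{main}) reads as follows.\vspace{1ex}

\emph{Let $A$ be a modular operad in spaces, graded by genus, with $A(g,n)$ connected for $g\geq0$ and $n\geq1$. Assume that for each fixed genus $g$, degree $i$ and prime field, the $i$-th Betti number of $A(g,n)$ is $o(2^n)$. Then $\colim_gH_*(A(g,n);\ZZ)$ is independent of $n\geq1$, and is the homology of an infinite loop space.}\vspace{1ex}

No uniformity in $g$ or $i$ is required, nor any homological stability, nor any presentation of $A$. The reason is a \emph{gap}. If a homology class is killed by capping off a leg, but survives the addition of $N$ handles, then the $2^N$ ways of distributing $N$ new legs between two old ones give linearly independent classes (Theorem \ref{gap}). The proof uses only the Frobenius relation in $\pi_0A$. The base $2$ is optimal.

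For manifolds, the estimate is needed only for configuration spaces, whose Betti numbers grow polynomially. We deduce that for \emph{any} closed connected oriented manifold, of \emph{any} dimension $d\geq2$, the homology of the diffeomorphism group fixing $n\geq1$ discs becomes independent of $n$ after stabilisation by $S^1\times S^{d-1}$. Moreover, any family of such manifolds which contains $S^d$ and $S^1\times S^{d-1}$ and is closed under connected sum has a moduli space whose group completion is the loop space of a cobordism category, and hence an infinite loop space (Theorem \ref{manifolds}). There is no condition on the parity of $d$ or on fundamental groups, and $d=4$ is allowed. For $d=2$, the theorem of Madsen-Weiss \cite{MW} is obtained from the main theorem of Galatius-Madsen-Tillmann-Weiss \cite{GMTW} without recourse to Harer stability.

These results fit into a pattern proposed by Berger \cite{Be}. His hypermoment categories give a common framework for Segal's category $\Gamma$ \cite{Se} and for the categories of graphs $\Omega$, $\Gamma_\updownarrow$ and $\UU$ which govern operads, properads and modular operads. In his table of examples, the group-like objects are identified with loop spaces of various orders in the classical cases, while for the categories of graphs they only receive a provisional name. We call an algebra \emph{group-like} if its spaces are non-empty and each gluing operation is an equivalence in each variable. With this definition, the missing entries are as follows (Theorem \ref{recognition} and Corollary \ref{bord}).

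\begin{center}\begin{tabular}{|c|c|c|}
\hline category & algebra in spaces & group-like algebra\\
\hline $\Gamma$ & $E_\infty$-space & connective spectrum \cite{Se}\\
\hline $\Omega$ & operad & connected spectrum under $\LL_\OO$\\
\hline $\Gamma_\updownarrow$ & properad & connected spectrum under $\LL_\PP$\\
\hline $\UU$ & modular operad & connected spectrum under $\LL_\MM$\\
\hline\end{tabular}\end{center}\vspace{1ex}

Here $\LL_\OO,\LL_\PP,\LL_\MM$ are the spectra of explicit symmetric monoidal categories of graphs, and $\LL_\MM$ turns out to be the spectrum of the unoriented one-dimensional cobordism category. The second row is a single-coloured counterpart of a theorem of Ba\v si\'c-Nikolaus \cite{BN}. Each algebra with non-empty spaces has a universal map to a group-like one. Our main result is best understood as saying when, for a modular operad, this map localises homology in the manner of McDuff-Segal \cite{MS}.

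All our statements concern infinite genus. We do not prove that homology stabilises in a range, and for $d>2$ we do not identify the resulting infinite loop spaces with those of Thom spectra. The homological results are for modular operads only.\vspace{1ex}

The article is organised as follows.\vspace{1ex}

Section 1 attaches a classifying spectrum to each operad, properad or modular operad. A formula for the free adjunction of univalent vertices yields the recognition theorem. We then relate classifying spectra to cobordism categories.

Section 2 introduces Frobenius structures and proves the gap theorem. It is elementary, and uses only the definition of a modular operad.

Section 3 combines the two into a group completion theorem, and applies it to diffeomorphism groups.

Appendix \ref{cospans} contains a short proof of Steinebrunner's theorem \cite{St1} that the category of cospans of finite sets has a contractible classifying space.

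\section{Classifying spectra}

We use $\infty$-categories and $\infty$-operads as in \cite{Lu}. All limits and colimits of spaces are homotopical. The classifying space of an $\infty$-category $\Cc$ is denoted $|\Cc|$. If $\Cc$ is symmetric monoidal, $\KK(\Cc)$ denotes the connective spectrum obtained by group completing the $E_\infty$-space $|\Cc|$. Thus $|\Cc|\simeq\Omega^\infty\KK(\Cc)$ whenever $|\Cc|$ is connected. A spectrum is \emph{connected} if its homotopy groups vanish in degrees $\leq0$. Connected spaces are non-empty.

\subsection{Graphs as bordisms}Let $\Bb$ be the symmetric monoidal $\infty$-category of finite sets and unoriented one-dimensional bordisms.

\begin{dfn}A \emph{graph} with vertices $S_1,\dots,S_m$ and set of \emph{legs} $S$ is a bordism $W:S_1\sqcup\dots\sqcup S_m\to S$. It is \emph{connected} if the space obtained from $W$ by attaching a cone on each $S_i$ is connected.

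Connected graphs form a suboperad $\MM$ of the coloured $\infty$-operad underlying $\Bb$. A \emph{modular operad} is an $\MM$-algebra in spaces.\end{dfn}

A modular operad thus consists of spaces $A(S)$, together with coherent gluing maps $A(S_1)\times\dots\times A(S_m)\to A(S)$ indexed by connected graphs. We write $A(n)$ if $S$ has $n$ elements. All $n\geq0$ are allowed. The interval, seen as a graph without vertices, provides a \emph{unit} in $A(2)$. The spaces of operations of $\MM$ are discrete, except for a component $BO(2)$ which corresponds to the circle without vertices.

The same definition can be made with oriented bordisms, so that legs are divided into inputs and outputs. Connected graphs without directed cycles then form an operad $\PP$ whose algebras are \emph{properads}, and rooted trees form an operad $\OO$ whose algebras are single-coloured \emph{operads}. Until Section \ref{cobordism}, $\GG$ denotes one of $\OO,\PP,\MM$, and ``algebra'' means $\GG$-algebra in spaces. The terminal algebra is denoted $*$.

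\begin{rmk}Such algebras can also be presented as Segal presheaves on categories of graphs, see \cite{Be,CH,HRY,St2}. Conventions about the circle without vertices vary in the literature. We only use the operadic presentation above.\end{rmk}

Limits and sifted colimits of algebras are computed colour by colour. Free algebras consist of graphs with labelled vertices, and every algebra is the realisation of a simplicial diagram of free ones, cf. \cite[Sections 3.1.3, 3.2 and 4.7.3]{Lu}.

\subsection{Stumps}We write $1$ for the colour with a single leg, and $S+k$ for the colour obtained by adding $k$ legs to $S$. In the oriented cases the leg of $1$ is an output, and the added legs are inputs. A vertex of colour $1$ is called a \emph{stump}.

Gluing along rooted trees gives each algebra $A$ an \emph{underlying operad} $O$, with $O(k)=A(1+k)$, and right $O$-modules $A_S$, with $A_S(k)=A(S+k)$. Let $\Oo$ be the symmetric monoidal envelope of $O$. Its objects are the finite sets $k$, and a morphism $k\to l$ is a map $\phi$ together with an operation of arity $\phi^{-1}(j)$ for each $j\in l$. Right modules are presheaves on $\Oo$, and $A_1$ is the representable presheaf $\Map_\Oo(-,1)$. An $O$-algebra $Z$ defines a functor $k\mapsto Z^k$ on $\Oo$, whose coend with $A_S$ is denoted $A_S\otimes_OZ$. Note that $A(1)=O(0)$ is the initial $O$-algebra.

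\begin{lma}\label{stumps}The functor $B\mapsto B(1)$ from algebras under $A$ to $O$-algebras has a left adjoint $Z\mapsto A[Z]$, and gluing induces equivalences $A_S\otimes_OZ\simeq A[Z](S)$. In particular,
$$A[*](S)\simeq\colim_{\Oo^\op}A_S\qquad\text{and}\qquad A[*](1)\simeq*.$$\end{lma}

\begin{proof}The functor preserves limits and sifted colimits, so the left adjoint exists. If $B$ is an algebra under $A$ with underlying operad $O'$, there is a natural gluing map $A_S\otimes_OB(1)\to B_S\otimes_{O'}B(1)\simeq B(S)$. For $B=A[Z]$ we obtain $\theta:A_S\otimes_OZ\to A[Z](S)$.

Both sides of $\theta$ preserve sifted colimits in $Z$, so we may take $Z$ free on a space $X$. Then $A[Z]$ is the coproduct of $A$ with the free algebra $F$ on $X$, placed in colour $1$, and $\theta$ becomes
$$\coprod_{k\geq0}\big(A(S+k)\times X^k\big)_{h\Sigma_k}\longrightarrow(A\amalg F)(S).$$
Both sides now preserve sifted colimits in $A$, so we may take $A$ free on a collection $E$. The target is then the space of connected graphs with legs $S$ whose vertices are labelled by $E$ or are stumps labelled by $X$. Removing the latter stumps leaves a connected $E$-labelled graph with additional legs labelled by $X$. This construction is inverse to $\theta$.

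Finally, the colimit of a representable presheaf is contractible.\end{proof}

\subsection{Recognition}Each $E_\infty$-space defines a \emph{constant} algebra over any operad, by restriction along the map to the commutative operad. For a connective spectrum $Y$, let $Y^c$ be the constant algebra on $\Omega^\infty Y$. The functor $Y\mapsto Y^c$ has a left adjoint $A\mapsto\KK(A)$. By the formula for operadic left Kan extensions,
$$\KK(A)\simeq\KK(\Ff(A)),$$
where $\Ff(*)$ is the symmetric monoidal envelope of $\GG$, and $\Ff(A)\to\Ff(*)$ is the left fibration with fibre $\prod_iA(S_i)$ over $(S_1,\dots,S_m)$. In other words, the objects of $\Ff(A)$ are finite families of elements of $A$, and the morphisms glue them along graphs. We put $\LL=\LL_\GG=\KK(*)$.

\begin{dfn}The \emph{classifying spectrum} $\BB A$ of an algebra $A$ is the cofibre of $\KK(A)\to\LL$, viewed as a spectrum under $\LL$.

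The algebra $A$ is \emph{group-like} if all $A(S)$ are non-empty, and each gluing map $A(S_1)\times\dots\times A(S_m)\to A(S)$ restricts to an equivalence $A(S_i)\to A(S)$ whenever all variables but the $i$-th are fixed.\end{dfn}

A map of connective spectra $\tau:\LL\to Y$ is the same as a map of algebras $\tau:*\to Y^c$. Let $\Lambda Y$ be the pullback of this map and of the zero map $*\to Y^c$. Thus $\Lambda Y(S)$ is the space of paths from $0$ to $\tau(S)$ in $\Omega^\infty Y$, and gluing is given by addition of paths. A map $A\to\Lambda Y$ amounts to a null-homotopy of $\KK(A)\to\LL\to Y$. Therefore $\BB$ is left adjoint to $\Lambda$. We denote the unit by $\eta:A\to\Lambda\BB A$.

If $Y$ is connected then $\Lambda Y$ is group-like. If all $A(S)$ are non-empty then $\KK(A)\to\LL$ is surjective on $\pi_0$, so that $\BB A$ is connected.

\begin{prp}\label{beta}Let $A$ be an algebra with underlying operad $O$.
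\begin{itemize}\item[(i)]For any $O$-algebra $Z$, the cofibre of $\KK(A)\to\KK(A[Z])$ corepresents the functor $Y\mapsto\Map_O(Z,Y^c)$. For $Z=*$ this cofibre is $\KK(\Oo)$, so that $A[*]\to*$ induces a map $\beta:\KK(\Oo)\to\BB A$.
\item[(ii)]If all spaces $A[*](S)$ are acyclic then $\beta$ is an equivalence.
\item[(iii)]At the colour $1$, the unit $\eta$ is the canonical map from $A(1)=\Map_\Oo(0,1)$ to the space of paths from $0$ to $1$ in $|\Oo|$, followed by the map induced by $\beta$.\end{itemize}\end{prp}

\begin{proof}(i) A map from the cofibre to $Y$ is a map $A[Z]\to Y^c$ under $A$, where $A\to Y^c$ is the zero map. By adjunction this is a map of $O$-algebras from $Z$ to the constant $O$-algebra. The left Kan extension of the terminal $O$-algebra to the commutative operad is $|\Oo|$, whence the second assertion.

(ii) For any algebra $B$, the space $|\Ff(B)|$ is a colimit over $\Ff(*)$ of finite products of values of $B$. Hence $|\Ff(A[*])|\to|\Ff(*)|$ is a homology equivalence of $E_\infty$-spaces. It induces a homology equivalence of bar constructions, which are connected infinite loop spaces. So $\KK(A[*])\to\LL$ is an equivalence.

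(iii) Let $Y=\KK(\Oo)$. The universal map $A[*]\to Y^c$ comes with a null-homotopy of its restriction to $A$, and $\eta$ is the image of this null-homotopy under $\beta$. At the colour $1$ we get the universal map of $O$-algebras $x:*\to Y^c$, together with a homotopy of $O$-algebra maps between zero and $O(0)\to*\to Y^c$. Since $O(0)$ is initial, this homotopy is essentially unique. It is therefore the one expressing that $x$ preserves nullary operations. As $x$ corresponds to the functor $\Oo\to|\Oo|\to\Omega^\infty Y$, it sends a nullary operation to the path defined by the corresponding morphism $0\to1$.\end{proof}

\begin{thm}\label{recognition}For operads, properads and modular operads, the functors $\BB$ and $\Lambda$ are inverse equivalences between group-like algebras and connected spectra under $\LL$. For any algebra $A$ with non-empty values, $\eta:A\to\Lambda\BB A$ is the universal map to a group-like algebra.\end{thm}

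\begin{proof}Let $A$ be group-like. For each colour $S$, gluing a chosen element $y\in A(S+1)$ to the root defines an equivalence of right modules $A_1\to A_S$. By Lemma \ref{stumps} all $A[*](S)$ are contractible, so $\beta$ is an equivalence.

The presheaf $A_1=\Map_\Oo(-,1)$ inverts all morphisms of $\Oo$. By Quillen's Theorem B, $\Map_\Oo(0,1)$ is the space of paths from $0$ to $1$ in $|\Oo|$. Moreover $|\Oo|$ is connected because $O(0)$ is non-empty. Proposition \ref{beta}iii now shows that $\eta$ is an equivalence at the colour $1$. Gluing with $y$ and with $\eta(y)$ shows that it is an equivalence at $S$.

On connected spectra $\Lambda$ is conservative, since $\Lambda Y(S)\simeq\Omega^{\infty+1}Y$. The triangle identity then implies that the counit is an equivalence there. The last assertion follows by adjunction.\end{proof}

\subsection{Cobordism categories}\label{cobordism}From now on $\GG=\MM$. Disjoint union of legs defines symmetric monoidal functors $\Ff(A)\to\Ff(*)\to\Bb$.

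\begin{dfn}A \emph{cobordism category} for a modular operad $A$ is a symmetric monoidal $\infty$-category $\Cc$ with an essentially surjective symmetric monoidal functor $\iota:\Bb\to\Cc$, and a symmetric monoidal equivalence $(\iota\emptyset\downarrow\iota)\simeq\Ff(A)$ over $\Bb$.\end{dfn}

This expresses that a morphism $\iota\emptyset\to\iota S$ decomposes uniquely into connected components, which are elements of $A$. See Steinebrunner \cite{St2} for the general relationship between modular operads and symmetric monoidal categories.

For instance, let $\Csp$ be the $(2,1)$-category of finite sets and cospans, and let $\iota:\Bb\to\Csp$ take a bordism to its set of components. An object of $(\iota\emptyset\downarrow\iota)$ is a map $T\to V$, i.e. a family of finite sets indexed by $V$. A morphism to $T'\to V'$ is a graph with vertex set $V$ and legs $T'$, whose set of components is identified with $V'$ under $T'$. So $\Csp$ is a cobordism category for $*$.

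\begin{lma}\label{cofibre}A cobordism category $\Cc$ for $A$ gives rise to a natural cofibre sequence $\KK(A)\to\KK(\Bb)\to\KK(\Cc)$.\end{lma}

\begin{proof}Let $\Dd$ be the symmetric monoidal $\infty$-category of triples $(c,T,f:c\to\iota T)$. The projection $\Dd\to\Bb$ has a right adjoint, so $|\Dd|\simeq|\Bb|$. The projection $\Dd\to\Cc$ is a cartesian fibration with fibres $(c\downarrow\iota)$. Its fibre $\Ff(A)$ over the unit acts on $\Dd$ over $\Cc$, preserving cartesian morphisms. Hence $|\Dd|$ is the colimit over $\Cc^\op$ of the modules $|c\downarrow\iota|$ over the $E_\infty$-space $R=|\Ff(A)|$.

We claim that each of these modules is free of rank one. We may assume $c=\iota S$. Acting on the identity of $c$ gives the functor
$$(\iota\emptyset\downarrow\iota)\to(\iota S\downarrow\iota),\qquad(T,f)\mapsto(S\sqcup T,1\otimes f).$$
Since $S$ is self-dual in $\Bb$ and $\iota$ preserves dualities, this functor has a right adjoint, which takes $g:\iota S\to\iota T'$ to its transpose $\iota\emptyset\to\iota(S\sqcup T')$. This proves the claim.

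It follows that the canonical map $|\Dd|_{hR}\to\colim_{\Cc^\op}*=|\Cc|$ is an equivalence. Thus $R\to|\Dd|\to|\Cc|$ is a cofibre sequence of $E_\infty$-spaces, and group completion preserves cofibre sequences.\end{proof}

\begin{prp}[Steinebrunner \cite{St1}]\label{contractible}The space $|\Csp|$ is contractible.\end{prp}

\begin{proof}A proof by the present methods is given in Appendix \ref{cospans}.\end{proof}

\begin{cor}\label{bord}The map $\LL_\MM\to\KK(\Bb)$ is an equivalence. If $\Cc$ is a cobordism category for $A$ then $\BB A\simeq\KK(\Cc)$.\end{cor}

\begin{proof}Apply Lemma \ref{cofibre} first to $\Csp$ and then to $\Cc$.\end{proof}

In other words, a group-like modular operad is an unoriented one-dimensional field theory with values in a connected Picard $\infty$-groupoid. By \cite{GMTW}, the infinite loop space of $\LL_\MM$ is $\Omega^{\infty-1}MTO(1)$.

\section{Frobenius structures and growth}

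The classical group completion theorem requires a commutativity hypothesis, without which the localisation of homology is badly behaved. For modular operads the corresponding hypothesis concerns path components only. We show that in its presence, the dependence of stable homology on the legs is either trivial or exponential.

\subsection{Stable homology}

\begin{dfn}A \emph{Frobenius structure} on a modular operad $A$ is a family of classes $c_S\in\pi_0A(S)$, for $S$ non-empty, such that
\begin{itemize}\item[(F1)]the family is invariant under bijections, and $c_2$ is the unit;
\item[(F2)]gluing $c_{S+1}$ and $c_{T+1}$ along one edge gives $c_{S\sqcup T}$, whenever $S\sqcup T\not=\emptyset$.\end{itemize}\end{dfn}

Suppose that $A$ is \emph{graded by genus}, i.e. $A(S)=\coprod_{g\geq0}A(g,S)$, and that gluing along a graph adds its first Betti number to the sum of the genera. If the spaces $A(0,S)$ are connected for $S\not=\emptyset$, then they define a Frobenius structure.

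We fix a Frobenius structure. Consider a connected graph with at least one leg, all of whose vertices are labelled by the classes $c_S$. Contracting a spanning tree, we obtain the following rule.
\begin{itemize}\item[(R)]\emph{The value of such a graph in $\pi_0A$ depends only on its set of legs and on its first Betti number.}\end{itemize}

For $a\in S$ and $j\notin S$, write $S+j=S\sqcup\{j\}$. We have three maps, well-defined up to homotopy:
$$\Delta_a^j:A(S)\to A(S+j),\qquad\mu_a^j:A(S+j)\to A(S),\qquad\eps_j:A(S+j)\to A(S).$$
The map $\Delta_a^j$ glues $c_3$ to the leg $a$, and names the two new legs $a$ and $j$. The map $\mu_a^j$ glues $c_3$ to both $a$ and $j$, and names the new leg $a$. The map $\eps_j$ \emph{caps off} the leg $j$ by gluing $c_1$ to it. By (R), we have $\eps_j\Delta_a^j=1$.

From now on each non-empty $S$ has a distinguished leg $a$. Put $\Pi=\pi_0A(1)$. An element $w\in\Pi$ acts on $A(S)$, up to homotopy, by $\Delta_a^j$ followed by gluing $w$ to $j$. By (R), this makes $\Pi$ a commutative monoid with neutral element $c_1$. Its action commutes with $\mu_a^j$, with $\Delta_b^j$ for all $b\in S$, and with $\eps_j$ for $j\not=a$. The \emph{handle} $t\in\Pi$ is obtained by joining two legs of $c_3$. It acts as $\mu_a^j\Delta_a^j$.

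For $w\in\Pi$, let $A(S)_w$ be the union of those components which are sent to $w$ by capping off all legs but $a$. The maps $\Delta_b^j$ and $\eps_j$ preserve this decomposition.

\begin{dfn}The \emph{stable homology} of $A$ is the localisation
$$H_*^\st(S)=H_*(A(S))[\Pi^{-1}]\qquad(S\not=\emptyset).$$
We say that $A$ has the \emph{Harer property} if $\eps_b:H_*^\st(S)\to H_*^\st(S-b)$ is an isomorphism for all $S$ and all legs $b\not=a$.\end{dfn}

The definition makes sense in each degree and for any coefficients, which are integral unless otherwise stated. Since $\eps_b$ is split by $\Delta_a^b$, only injectivity is at stake. The kernels of $\eps_b$ are natural direct summands, and localisation is exact. Hence these kernels satisfy the universal coefficient theorem, and the Harer property holds over $\ZZ$ if and only if it holds over every prime field. The same is true if only $t$ is inverted.

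If $A$ is graded by genus and the $A(g,S)$ are connected for $S\not=\emptyset$, then $\Pi\cong\NN$ is generated by $t$, and $A(S)_g=A(g,S)$. In this case $H_*^\st(S)$ is a direct sum, indexed by $\ZZ$, of copies of $\colim_gH_*(A(g,S))$.

\subsection{The gap}In this subsection, homology has coefficients in a field, and $b_i$ denotes the $i$-th Betti number. Fix a second leg $b\not=a$ in $S$. For a finite set $N$ of new labels we put
$$D^j=\Delta_b^j-\Delta_a^j\qquad\text{and}\qquad D^N=\prod_{j\in N}D^j.$$
These are operators on homology, which compare the two places at which new legs can be attached. We use the notations $\Delta_a^N$, $\mu_a^N$ and $\eps_N$ in the same way.

\begin{lma}\label{count}Let $V(J)$ be vector spaces indexed by the subsets $J$ of a finite set $N$. Assume given maps $\Delta_a^j,\Delta_b^j:V(J)\to V(J+j)$ and $\eps_j:V(J+j)\to V(J)$ for $j\notin J$, such that $\eps_j\Delta_a^j=\eps_j\Delta_b^j=1$, and such that maps with distinct labels $j$ commute.

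If $\dim V(N)<2^{|N|}$ then $D^N:V(\emptyset)\to V(N)$ is zero.\end{lma}

\begin{proof}Let $x\in V(\emptyset)$. There is a non-trivial linear relation
$$\sum_{J\subset N}\lambda_J\,\Delta_a^{N-J}D^Jx=0.$$
Choose $I$ minimal with $\lambda_I\not=0$, and apply $\eps_{N-I}$. Since $\eps_jD^j=0$, the terms with $J\not\subset I$ vanish. What remains is $\lambda_ID^Ix=0$. Hence $D^Nx=D^{N-I}D^Ix=0$.\end{proof}

The next lemma is the only place where we need gluing along graphs with cycles in an essential way.

\begin{lma}\label{handle}Let $x$ be a class in $H_i(A(S))$ or in $H_i^\st(S)$. If $\eps_bx=0$ and $D^Nx=0$, then $t^{|N|}x=0$.\end{lma}

\begin{proof}Let $e=\Delta_a^b\mu_a^b$ be the operator which merges the legs $a,b$ and splits them again. The composite $\mu_a^j\Delta_b^j$ is also given by a tree joining the old legs $a,b$ to the new legs $a,b$. By (R) it equals $e$. Therefore
\begin{equation}\label{frobenius}\mu_a^jD^j=e-t.\end{equation}
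Again by (R), $\mu_a^j$ commutes with $D^{j'}$ and with $\mu_a^{j'}$ for $j'\not=j$. Thus
$$(e-t)^{|N|}x=\mu_a^ND^Nx=0.$$
As $e$ and $t$ commute, $t^{|N|}x$ lies in the image of $e$. In particular $t^{|N|}x=\Delta_a^by$ for some $y$. Capping off $b$ gives $y=\eps_bt^{|N|}x=t^{|N|}\eps_bx=0$.\end{proof}

\begin{thm}\label{gap}Let $A$ be a modular operad with a Frobenius structure. Fix a degree $i$ and a field of coefficients.
\begin{itemize}\item[(i)]Let $n\geq2$. If $b_i(A(n+r)_w)<2^r$, then $t^r$ annihilates the kernel of the capping map $H_i(A(n)_w)\to H_i(A(n-1)_w)$.
\item[(ii)]If $b_i(A(n)_w)=o(2^n)$ for each $w\in\Pi$, then $A$ has the Harer property in degree $i$.
\item[(iii)]Either $A$ has the Harer property in degree $i$, or there is an $n$ such that $\dim H_i^\st(n+r)\geq2^r$ for all $r\geq0$.\end{itemize}\end{thm}

\begin{proof}(i) Let $|S|=n$ and $|N|=r$. By (R), Lemma \ref{count} applies to $V(J)=H_i(A(S+J)_w)$. So $D^N$ vanishes on $H_i(A(S)_w)$, and we conclude by Lemma \ref{handle}.

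(ii) For each $n$ and $w$, the hypothesis of (i) holds for large $r$. The kernel of $\eps_b$ is the sum of its intersections with the $H_i(A(S)_w)$, so it vanishes once $t$ is inverted.

(iii) Suppose that $\eps_b$ kills a non-zero class $x\in H_i^\st(S)$. Since $t$ acts invertibly, Lemma \ref{handle} shows that $D^Nx\not=0$ for all $N$. Now apply Lemma \ref{count} to $V(J)=H_i^\st(S+J)$.\end{proof}

\begin{exms}\label{examples}(a) \emph{Surfaces.} Let $A(g,n)$ be the moduli space of oriented surfaces of genus $g$ with $n$ parametrised boundary circles. Let $x\in H_1(A(0,2))$ be the Dehn twist on the annulus. Capping off one boundary circle kills $x$. The class $D^Nx$ is killed by capping off any leg in $N$. The first homology of a pure framed braid group is detected on pairs of strands, so $D^Nx=0$ for $|N|=3$. Lemma \ref{handle} then says that the boundary twist is null-homologous in genus $3$, in accordance with the perfectness of mapping class groups from genus $3$ on.\vspace{1ex}

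(b) \emph{The base $2$ is optimal.} Let $V(S)$ be the free abelian group on the set $2^S$ of subsets of $S$. A cospan $S\to X\leftarrow T$ gives a span $2^S\leftarrow2^X\to2^T$, and hence a linear map $V(S)\to V(T)$. Since pushouts are taken to pullbacks, $V$ is a functor on $\Csp$.

For a connected graph $W$ with vertices $S_1,\dots,S_m$ and legs $S$, let $W_i$ be the cospan from $S_i$ to $S$ formed by the components of $W$ after coning off all $S_j$ with $j\not=i$. The formula $(x_1,\dots,x_m)\mapsto\sum_iV(W_i)x_i$ is compatible with substitution of graphs. It makes the Eilenberg-Mac Lane spaces $A(S)=K(V(S),1)$ into a modular operad. These spaces are connected, so $A$ has a Frobenius structure and $\Pi$ is trivial. We get $\dim H_1^\st(n)=2^n$.\end{exms}

\begin{rmk}The maps $\Delta_a^j$ and $\eps_j$ make $N\mapsto H_i(A(S+N))$ an $\mathrm{FI}\sharp$-module in the sense of Church-Ellenberg-Farb \cite{CEF}, and Lemma \ref{count} is the usual count of cross-effects. The disappearance of reduced polynomial terms under stabilisation is a familiar theme in functor homology, see e.g. Djament-Vespa \cite{DV}. What is specific to modular operads is identity (\ref{frobenius}), which converts polynomial behaviour in the legs into torsion for the handle.\end{rmk}

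\section{Group completion}

We now show that the Harer property is what is needed for the map $\eta$ of Theorem \ref{recognition} to localise homology. The passage from a Harer-type hypothesis to an infinite loop space is Tillmann's idea \cite{Ti}, developed for operads in \cite{BBPTY}, and the first part of the theorem below is a version of it. The second part takes the place of the positive boundary surgery of \cite{GMTW,GRW1,St1}. It will be a consequence of Lemma \ref{stumps}.

\subsection{The general theorem}The space $A(\emptyset)$ can be enlarged at will without changing the other $A(S)$, and this changes $\BB A$. It must therefore be normalised. A point of $A(1)$ in the component $c_1$ determines a functor to $\Oo$ from the category of finite sets and injections. Restricting $A_\emptyset$ along it gives a semi-simplicial space $[p]\mapsto A(\{0,\dots,p\})$, augmented over $A(\emptyset)$, whose face maps cap off legs.

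\begin{dfn}A modular operad with Frobenius structure is \emph{capped} if the realisation of this semi-simplicial space maps to $A(\emptyset)$ by a homology equivalence.\end{dfn}

\begin{thm}\label{completion}Let $A$ be a modular operad with a Frobenius structure.
\begin{itemize}\item[(i)]If $A$ has the Harer property then, for every non-empty $S$, the stable homology $H_*^\st(S)$ is the homology of the infinite loop space $\Omega|\Oo|$.
\item[(ii)]If moreover $A$ is capped then $\beta:\KK(\Oo)\to\BB A$ is an equivalence, and for every non-empty $S$ the map $\eta$ induces an isomorphism
$$H_*(A(S))[\Pi^{-1}]\cong H_*(\Lambda\BB A(S)).$$
For any cobordism category $\Cc$ for $A$ we have $\Lambda\BB A(S)\simeq\Omega|\Cc|$.
\item[(iii)]Conversely, if $\eta$ induces such isomorphisms then $A$ has the Harer property.\end{itemize}\end{thm}

\begin{proof}The root is the distinguished leg of $A_1(k)=A(1+k)$. Each $w\in\Pi$ acts at the distinguished leg, so it defines an endomorphism of the right module $A_S$ for $S\not=\emptyset$. These endomorphisms satisfy the relations of $\Pi$ up to homotopy. For any diagram of spaces $X$ on an $\infty$-category $\Jj$ with such an action, exactness of localisation gives a natural spectral sequence
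\begin{equation}\label{ss}H_p\big(\Jj;H_q(X)[\Pi^{-1}]\big)\Longrightarrow H_{p+q}\big(\colim_\Jj X\big)[\Pi^{-1}].\end{equation}

(i) We first show that the presheaf $k\mapsto H_*^\st(1+k)$ inverts each morphism $f:k\to l$ of $\Oo$. By the Harer property, $\Delta_a^l:H_*^\st(1)\to H_*^\st(1+l)$ and $\eps_k:H_*^\st(1+k)\to H_*^\st(1)$ are isomorphisms. The morphism $f$ consists of $l$ operations. Capping off their inputs gives classes $w_1,\dots,w_l\in\Pi$, and $\eps_kf^*\Delta_a^l$ is the action of $w_1\cdots w_l$. This is invertible, hence so is $f^*$.

Let $\tilde\Oo\to\Oo$ be the pullback of the fibration of paths in $|\Oo|$ starting at $0$. Then $|\tilde\Oo|$ is contractible. The colimit over $\tilde\Oo^\op$ of $A_1=\Map_\Oo(-,1)$ is the fibre of $\tilde\Oo$ over $1$, that is, the space $P$ of paths from $0$ to $1$. The monoid $\Pi$ acts on $P$ by concatenation with loops, hence invertibly. By the previous paragraph, the coefficients in (\ref{ss}) form a local system on the contractible space $|\tilde\Oo|$. So the spectral sequence collapses, and the canonical map $A(1)\to P$ induces an isomorphism
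\begin{equation}\label{paths}H_*(A(1))[\Pi^{-1}]\cong H_*(P).\end{equation}
Since $O(0)$ is non-empty, $|\Oo|$ is a connected $E_\infty$-space, and $P\simeq\Omega|\Oo|$. The case of general $S$ follows from the Harer property.

(ii) We show that all $A[*](S)$ are acyclic. Suppose first that $S\not=\emptyset$. Gluing $c_{S+1}$ to the root is a map of right modules $A_1\to A_S$ which commutes with $\Pi$ up to homotopy. It is a section of a capping map, so it induces isomorphisms on stable homology. By (\ref{ss}) and Lemma \ref{stumps}, the map $*\simeq A[*](1)\to A[*](S)$ becomes a homology isomorphism once $\Pi$ is inverted. But the action of $w\in\Pi$ on $A[*](S)$ depends only on the image of $w$ in the contractible space $A[*](1)$. It thus agrees with the action of $c_1$, which is trivial. So $A[*](S)$ is acyclic.

For $S=\emptyset$, consider the semi-simplicial right module $[p]\mapsto A_{\{0,\dots,p\}}$, augmented over $A_\emptyset$. We claim that the augmentation is a homology equivalence at each object $k$ of $\Oo$. For $k=0$ this holds because $A$ is capped. For $k>0$, choose a leg $a\in k$. The maps $\Delta_a^j$, with the new leg $j$ placed first, then form a contracting homotopy of the augmented complex $p\mapsto H_q(A(\{0,\dots,p\}+k))$. This proves the claim. Taking colimits over $\Oo^\op$, we find that $A[*](\emptyset)$ has the homology of a semi-simplicial space with acyclic terms. So it is acyclic too.

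By Proposition \ref{beta}ii, $\beta$ is an equivalence. By Proposition \ref{beta}iii and (\ref{paths}), $\eta$ induces the stated isomorphism for $S=1$. For other $S$, use that $\eta$ commutes with the capping maps, which are invertible on both sides. The last assertion follows from Corollary \ref{bord}. Indeed $|\Cc|$ is connected, because every object $\iota S$ receives a morphism from $\iota\emptyset$.

(iii) All $A(S)$ are non-empty, so $\Lambda\BB A$ is group-like, and its capping maps are equivalences.\end{proof}

\begin{cor}\label{main}Let $A$ be a modular operad with a Frobenius structure. Assume that $b_i(A(n)_w)=o(2^n)$ for each degree $i$, each $w\in\Pi$ and each prime field. Then the integral stable homology $H_*^\st(n)$ is independent of $n\geq1$, and is the homology of an infinite loop space.

In particular, if $A$ is graded by genus, the $A(g,n)$ are connected for $n\geq1$, and $b_i(A(g,n))=o(2^n)$ for all $g$, $i$ and prime fields, then for all $n\geq1$
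$$\colim_gH_*(A(g,n);\ZZ)\cong H_*(\Omega_0|\Oo|;\ZZ).$$\end{cor}

\begin{proof}Combine Theorem \ref{gap}ii and Theorem \ref{completion}i. In the graded case, the summands of $H_*^\st(n)$ correspond to the components of $\Omega|\Oo|$.\end{proof}

\subsection{Diffeomorphism groups}Fix $d\geq2$ and put $U=S^1\times S^{d-1}$. Let $\Ww$ be a set of oriented diffeomorphism classes of closed connected oriented smooth $d$-manifolds which contains $S^d$ and $U$, and is closed under connected sum. For such a manifold $M$, let $M_S$ (or $M_n$) be the complement of the interiors of disjoint discs indexed by $S$. We write $\Diff_\partial(M_S)$ for the group of diffeomorphisms fixing a collar of the boundary.

Let $\Cc_\Ww$ be the following part of the oriented $d$-dimensional cobordism category. Its objects are the manifolds $S\times S^{d-1}$ for finite sets $S$. Its morphism spaces are the moduli spaces of those bordisms all of whose components belong to $\Ww$ once their boundary spheres are filled in. Gluing along spheres creates only connected sums and summands $U$. So $\Cc_\Ww$ is closed under composition, and is symmetric monoidal under disjoint union.

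\begin{thm}\label{manifolds}Let $d\geq2$.
\begin{itemize}\item[(i)]For every closed connected oriented $d$-manifold $M$ and every $n\geq1$, filling in a boundary sphere induces an isomorphism in integral homology
$$\colim_gH_*\big(B\Diff_\partial((M\#gU)_{n+1})\big)\cong\colim_gH_*\big(B\Diff_\partial((M\#gU)_n)\big).$$
\item[(ii)]For every $\Ww$ as above, the group completion of $\coprod_{M\in\Ww}B\Diff_\partial(M_1)$ under boundary connected sum is weakly equivalent to the infinite loop space $\Omega|\Cc_\Ww|$.\end{itemize}\end{thm}

We first describe the modular operad. For a $1$-manifold $W$, let $\iota W$ be the sphere bundle of $TW\oplus\mathbb{R}^{d-1}$. Its stable tangent bundle is the pullback of $TW\oplus TW$, so it is canonically oriented. This defines an essentially surjective symmetric monoidal functor $\iota:\Bb\to\Cc_\Ww$. The lax monoidal functor $S\mapsto\Map(\emptyset,\iota S)$ restricts to an $\MM$-algebra, in which the connected manifolds form a subalgebra $A$. By isotopy extension,
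\begin{equation}\label{borel}A(S)\simeq\coprod_{M\in\Ww}\Emb^+(S\times D^d,M)_{h\Diff^+(M)},\end{equation}
where $+$ indicates preservation of orientation. For $S\not=\emptyset$ this is $\coprod_MB\Diff_\partial(M_S)$. Decomposing a manifold into its components shows that $\Cc_\Ww$ is a cobordism category for $A$.

We have $\pi_0A(S)=\Ww$, and gluing along one edge is connected sum. So the sphere $S^d$ defines a Frobenius structure, with $\Pi=\Ww$ and $t=U$. The Betti numbers of $A(S)_M$ need not be finite. We therefore apply Lemma \ref{count} fibrewise.

\begin{lma}\label{fibrewise}Let $a\not=b$ be legs in $S$. With coefficients in any field, each class $x\in H_i(A(S)_M)$ is killed by $D^N$ for some $N$.\end{lma}

\begin{proof}Let $X$ be the interior of $M_S$. The capping map $A(S+N)_M\to A(S)_M$ has fibre $F_N=\Emb^+(N\times D^d,X)$, which is equivalent to the configuration space of $N$ points with oriented frames. The maps $\Delta_a^j$, $\Delta_b^j$ and $\eps_j$ are maps over $A(S)_M$. On fibres, they insert a disc near the boundary sphere $a$ or $b$, or forget a disc. In particular they satisfy the relations of Lemma \ref{count} on the homology of the fibres.

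The Betti numbers of $F_N$ grow at most polynomially in $r=|N|$. To see this, forget the points one at a time. The fibres are complements $X-Q$ of finite sets $Q$. The monodromy is trivial on $H_*(X)$ and on $H_*(X,X-Q)$, hence unipotent on $H_*(X-Q)$. The frames contribute a principal bundle with connected group $SO(d)^r$. So the Poincar\'e series of $F_N$ is bounded coefficientwise by
$$\big(P_{SO(d)}(z)\,(P_X(z)+rz^{d-1})\big)^r.$$
As $X$ is connected and $d\geq2$, the expression inside the outer brackets has constant term $1$. Each coefficient of its $r$-th power is thus bounded by a polynomial in $r$.

Given $N$, apply Lemma \ref{count} to $V(J)=H_q(F_{N+J})$. For $N'$ large enough, $D^{N'}$ vanishes on $H_q(F_N)$ for all $q\leq i$. Now $D^{N'}$ is a linear combination of maps of fibrations over $A(S)_M$. It induces a map of Serre spectral sequences which is zero on $E^2_{p,q}$ for $q\leq i$. Consequently
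$$D^{N'}:H_i(A(S+N)_M)\to H_i(A(S+N+N')_M)$$
lowers the Serre filtration. Starting from $x$ and repeating this $i+1$ times, we reach zero.\end{proof}

\begin{proof}[Proof of Theorem \ref{manifolds}](i) Choose $\Ww$ containing $M$. By Lemmas \ref{fibrewise} and \ref{handle}, over any field, each class in the kernel of $\eps_b$ is killed by a power of $t$. So $\eps_b$ becomes an isomorphism in the colimit along $t$, over every field and hence over $\ZZ$.

(ii) By (i), $A$ has the Harer property. We check that it is capped. The semi-simplicial space $[p]\mapsto\Emb^+(\{0,\dots,p\}\times D^d,M)$ is equivalent to that of tuples of framed points of $M$ with distinct underlying points. This is a topological flag complex in which any finite set of vertices has a common neighbour. Its realisation is therefore weakly contractible, by \cite[Theorem 6.2]{GRW1}. Taking homotopy orbits as in (\ref{borel}) shows that $A$ is capped.

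The monoid $\Ww$ is countable. Let $A_\infty$ be the telescope of $A(1)$ along a sequence in which each element of $\Ww$ occurs infinitely often. Theorem \ref{completion}ii provides a homology equivalence $A_\infty\to\Omega|\Cc_\Ww|$. On the other hand, boundary connected sum makes $A(1)$ a homotopy commutative monoid, whose translations are the given action of $\Ww$. By the group completion theorem, in the form of \cite{RW}, the map $A_\infty\to\Omega BA(1)$ is acyclic. As $\Omega|\Cc_\Ww|$ has abelian fundamental groups, our homology equivalence factors through this acyclic map. We obtain a homology equivalence $\Omega BA(1)\to\Omega|\Cc_\Ww|$ between loop spaces, which is a weak equivalence.\end{proof}

\begin{rmk}The smallest choice of $\Ww$ consists of the connected sums $gU$. So the plus construction of $\colim_gB\Diff_\partial((gU)_1)$ is an infinite loop space in every dimension. The largest choice consists of all closed connected oriented $d$-manifolds. In either case, the evident action of little discs only gives $d$ deloopings.

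For $d=2$ these choices coincide, and $\Cc_\Ww$ is equivalent to the whole oriented cobordism category. The main theorem of \cite{GMTW} identifies $\Omega|\Cc_\Ww|$ with $\Omega^\infty MTSO(2)$, so Theorem \ref{manifolds}ii becomes the theorem of Madsen-Weiss \cite{MW}. Neither arc complexes nor positive boundary surgery enter into this deduction.\end{rmk}

\appendix

\section{The category of cospans}\label{cospans}

Steinebrunner deduces Proposition \ref{contractible} from a general surgery theorem \cite{St1}. We derive it from Lemma \ref{stumps}, Proposition \ref{beta} and Lemma \ref{cofibre}, none of which depends on it. As in the surgery argument, the idea is to connect every component to a point at infinity. The homotopy which does so comes here from the fact that a non-trivial idempotent disappears under group completion.

\subsection{Labelled cospans}Let $E=\{1,e\}$ be the commutative monoid with $e^2=e$, and let $E^c$ be the constant modular operad on $E$. Let $\Csp(E)$ be the $(2,1)$-category of cospans $S\to X\leftarrow T$ in which the points of $X$ are labelled by $E$. Labels are multiplied when points are identified under composition. Labelling all points by $1$ defines a symmetric monoidal functor $s_1:\Csp\to\Csp(E)$. Through this functor, $\Csp(E)$ is a cobordism category for $E^c$.

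\begin{lma}\label{labels}The functor $s_1$ induces an equivalence of classifying spaces.\end{lma}

\begin{proof}For the terminal modular operad, $O$ is the commutative operad and all the modules $A_S$ are equivalent to $A_1$. Lemma \ref{stumps} therefore gives $*[E]\simeq E^c$. By Proposition \ref{beta}i, the cofibre of $\KK(*)\to\KK(E^c)$ is the group completion of $E$. This is trivial, since a monoid with an absorbing element has a contractible classifying space. By Lemma \ref{cofibre}, $\KK(s_1)$ is an equivalence. Both classifying spaces are connected, so $|s_1|$ is an equivalence.\end{proof}

\subsection{Proof of Proposition \ref{contractible}}Let $s_e:\Csp\to\Csp(E)$ label all points by $e$. It preserves composition, though not identities. It thus induces a map of semi-simplicial nerves, and hence of classifying spaces. Both $s_1$ and $s_e$ are sections of the functor which forgets labels. By Lemma \ref{labels} the latter induces an equivalence, so $|s_1|$ and $|s_e|$ are homotopic.

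Define a functor $q:\Csp(E)\to\Csp$ as follows. It adds a point $\infty$ to each of the three sets of a cospan, and identifies all points labelled $e$ with $\infty$. This construction is compatible with pushouts and identities.

The composite $qs_1$ is disjoint union with $\{\infty\}$. Any morphism $\emptyset\to\{\infty\}$ gives a natural transformation from the identity to $qs_1$, so $|qs_1|$ is homotopic to the identity.

The composite $qs_e$ takes every morphism to a cospan of non-empty sets whose middle term is a point. Such cospans are closed under composition, and there is a contractible groupoid of them between any two non-empty sets. So $|qs_e|$ factors through a contractible space. The identity of $|\Csp|$ is therefore null-homotopic.\qed

\begin{thebibliography}{99}

\bibitem{BN}M. Ba\v si\'c and T. Nikolaus -- \emph{Dendroidal sets as models for connective spectra}, J. K-Theory \textbf{14} (2014), 387--421.

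\bibitem{BBPTY}M. Basterra, I. Bobkova, K. Ponto, U. Tillmann and S. Yeakel -- \emph{Infinite loop spaces from operads with homological stability}, Adv. Math. \textbf{321} (2017), 391--430.

\bibitem{Be}C. Berger -- \emph{Moment categories and operads}, Theory Appl. Categ. \textbf{38} (2022), arXiv:2102.00634.

\bibitem{CH}H. Chu and R. Haugseng -- \emph{Homotopy-coherent algebra via Segal conditions}, Adv. Math. \textbf{385} (2021), 107733.

\bibitem{CEF}T. Church, J. S. Ellenberg and B. Farb -- \emph{FI-modules and stability for representations of symmetric groups}, Duke Math. J. \textbf{164} (2015), 1833--1910.

\bibitem{DV}A. Djament and C. Vespa -- \emph{Sur l'homologie des groupes d'automorphismes des groupes libres \`a coefficients polynomiaux}, Comment. Math. Helv. \textbf{90} (2015), 33--58.

\bibitem{GMTW}S. Galatius, I. Madsen, U. Tillmann and M. Weiss -- \emph{The homotopy type of the cobordism category}, Acta Math. \textbf{202} (2009), 195--239.

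\bibitem{GRW1}S. Galatius and O. Randal-Williams -- \emph{Stable moduli spaces of high-dimensional manifolds}, Acta Math. \textbf{212} (2014), 257--377.

\bibitem{GRW2}S. Galatius and O. Randal-Williams -- \emph{Homological stability for moduli spaces of high dimensional manifolds. II}, Ann. of Math. \textbf{186} (2017), 127--204.

\bibitem{GK}E. Getzler and M. Kapranov -- \emph{Modular operads}, Compositio Math. \textbf{110} (1998), 65--126.

\bibitem{HRY}P. Hackney, M. Robertson and D. Yau -- \emph{A graphical category for higher modular operads}, Adv. Math. \textbf{365} (2020), 107044.

\bibitem{Ha}J. L. Harer -- \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. \textbf{121} (1985), 215--249.

\bibitem{HV}A. Hatcher and K. Vogtmann -- \emph{Homology stability for outer automorphism groups of free groups}, Algebr. Geom. Topol. \textbf{4} (2004), 1253--1272; erratum with N. Wahl, ibid. \textbf{6} (2006), 573--579.

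\bibitem{HW}A. Hatcher and N. Wahl -- \emph{Stabilization for mapping class groups of $3$-manifolds}, Duke Math. J. \textbf{155} (2010), 205--269.

\bibitem{Lu}J. Lurie -- \emph{Higher Algebra}, version of September 2017.

\bibitem{MW}I. Madsen and M. Weiss -- \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. \textbf{165} (2007), 843--941.

\bibitem{MS}D. McDuff and G. Segal -- \emph{Homology fibrations and the ``group-completion'' theorem}, Invent. Math. \textbf{31} (1976), 279--284.

\bibitem{RW}O. Randal-Williams -- \emph{`Group-completion', local coefficient systems and perfection}, Q. J. Math. \textbf{64} (2013), 795--803.

\bibitem{Se}G. Segal -- \emph{Categories and cohomology theories}, Topology \textbf{13} (1974), 293--312.

\bibitem{St1}J. Steinebrunner -- \emph{The surface category and tropical curves}, arXiv:2111.14757.

\bibitem{St2}J. Steinebrunner -- \emph{$2$-dimensional TFTs via modular $\infty$-operads}, arXiv:2506.22104.

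\bibitem{Ti}U. Tillmann -- \emph{On the homotopy of the stable mapping class group}, Invent. Math. \textbf{130} (1997), 257--275.

\end{thebibliography}
\end{document}
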